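\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newcommand{\tO}{\tilde O}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Directed Spanners Beyond the Flow-Based Linear Program}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized polynomial-time $O(n^{0.499})$-approximation for the directed $k$-spanner problem, for every $k\ge1$ and arbitrary edge-lengths. The best previous ratio was the $O(\sqrt n\log n)$ of Berman et al., which improved on the $\tO(n^{2/3})$ of Dinitz and Krauthgamer. We also determine, up to $n^{o(1)}$ factors, the integrality gap of the flow-based linear program behind those algorithms. With arbitrary lengths it is $n^{1/2\pm o(1)}$ for every fixed $k>1$, so our algorithm does polynomially better than the gap. With unit lengths and fixed $k\ge3$ it is $n^{(h-1)/(2h-1)\pm o(1)}$, where $h=\lceil k/2\rceil$. The matching rounding algorithm improves the known ratio for every fixed $k\ge5$, for example to $\tO(n^{2/5})$ for $k=5,6$.

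The main idea is that rounding can lose a factor of nearly $\sqrt n$ only when the paths available to each demand are almost rigid. In that case one guessed edge of an optimal solution reveals many others.
\end{abstract}

\section{Introduction}

This paper concerns the approximability of directed spanners and the extent to which linear programming explains it. The best known algorithms round the flow-based linear programming (LP) relaxation of Dinitz and Krauthgamer~\cite{DK11}, or a close relative of it. We find the polynomial order of the integrality gap of this relaxation, and we give an algorithm that beats the gap.

\subsection{Spanner Problems}

Let $G=(V,E)$ be a simple digraph on $n$ vertices with nonnegative rational edge-lengths $\ell$. For $H\subseteq E$, write $d_H$ for the distance in $(V,H)$. The set $H$ is a \emph{$k$-spanner}~\cite{PS89} if $d_H(s,t)\le k\,d_G(s,t)$ for all edges $(s,t)$, or equivalently for all pairs. The \emph{directed $k$-spanner problem} asks for a $k$-spanner with the fewest edges, and we denote this number by $\OPT$. The stretch $k$ may depend on $n$. Components can be treated separately, so we assume that $G$ is weakly connected. In particular $\OPT\ge n-1$.

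Dinitz and Krauthgamer~\cite{DK11} gave an $\tO(n^{2/3})$-approximation for all $k$ and all lengths. They also proved an integrality gap of $\Omega(n^{1/3-\epsilon}/k)$ for their LP. Berman, Bhattacharyya, Makarychev, Raskhodnikova and Yaroslavtsev~\cite{BBMRY13} improved the ratio to $O(\sqrt n\log n)$; see also~\cite{BM10}. With unit lengths, $\tO(n^{1/3})$ is known for $k=3$~\cite{BBMRY13} and $k=4$~\cite{DZ16}. To our knowledge these bounds have not been improved since (see, e.g., the account in~\cite{CJMN25}). On the negative side, approximation within $2^{\log^{1-\epsilon}n}$ is quasi-NP-hard~\cite{EP07}, and polynomial integrality gaps persist in the Lasserre hierarchy~\cite{DNZ20}.

\subsection{Results}

Table~\ref{tab:results} summarizes our results.

\paragraph{General stretch and lengths.}
Our main result is an $\tO(n^{1/2-1/625})$-approximation, and hence an $O(n^{0.499})$-approximation, for all $k\ge1$ and arbitrary lengths (Section~\ref{sec:main}). The ratio does not depend on $k$ or on the aspect ratio of the lengths. More generally, given any set of vertex pairs, each with its own distance bound, the algorithm meets all the bounds using $O(n^{0.499}(\OPT+n))$ edges.

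\paragraph{Fixed stretch and unit lengths.}
Put $h=\lceil k/2\rceil$. For fixed $k\ge3$ and unit lengths we round the LP with a loss of $\tO(n^{(h-1)/(2h-1)})$ (Section~\ref{sec:unit}). This recovers the known exponent for $k=3,4$ and improves it for every $k\ge5$.

\paragraph{Integrality gap.}
This exponent is the exact exponent of the integrality gap, for every fixed $k\ge3$ (Section~\ref{sec:gap}). With arbitrary lengths the gap is $n^{1/2-o(1)}$ for every fixed $k>1$, which matches the upper bound of~\cite{BBMRY13}. It was suggested in~\cite{DK11} that the integrality gap might be the true approximability threshold. Our results refute this for arbitrary lengths, and for unit lengths with any fixed $k\ge313$.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l||l|l|l|}
\hline
Setting & Our approximation & Previous & Gap, fixed $k>1$ (Thm~\ref{thm:gap})\\
\hline\hline
any lengths, any $k$ & $O(n^{0.499})$ (Thm~\ref{thm:main}) & $O(\sqrt n\log n)$ & $n^{1/2\pm o(1)}$\\
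\hline
unit, fixed $k\ge5$ & $\tO(n^{(h-1)/(2h-1)})$ (Thm~\ref{thm:unit}) & $O(\sqrt n\log n)$ & $n^{(h-1)/(2h-1)\pm o(1)}$\\
\hline
unit, $k=3,4$ & $\tO(n^{1/3})$ (Thm~\ref{thm:unit}) & $\tO(n^{1/3})$ & $n^{1/3\pm o(1)}$\\
\hline
\end{tabular}
\caption{Our bounds and those of~\cite{BBMRY13,DZ16}. Here $h=\lceil k/2\rceil$.}
\label{tab:results}
\end{table}

\subsection{Techniques}

Suppose that the short paths between the ends of an edge cover $N$ vertices. Random shortest-path trees take care of this edge at a loss of about $n/N$~\cite{BGJRW09,DK11}, and independent rounding does so at a loss of about $N$~\cite{BBMRY13}. The two balance at $\sqrt n$. We apply both with a slightly smaller budget and study what is left.

After rounding, the beginning and the end of an optimal path can be replaced by sampled edges. What remains is a middle part, which we call the \emph{core}. If many pairs of vertices could serve as the ends of a core, we connect random pairs and succeed. Otherwise an exchange argument confines the core to one of about $\sqrt n$ very small vertex sets. An edge of the optimum then nearly determines the cores through it. We guess one such edge and propagate for three steps, which finds a set of edges that makes good progress for its size. If no guess works, we learn an inequality that the optimum satisfies and the fractional solution violates. We then reweight, in the manner of Clarkson~\cite{Cla95}. The propagation is reminiscent of algorithms for Label Cover and Densest $k$-Subgraph~\cite{CHK09,BCCFV10}.

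The main technical obstacle is that a core may have many edges, with lengths on many scales. Lemma~\ref{lem:few} overcomes it by a binary search over scales. Its union bound extends the antispanner argument of~\cite{BBMRY13}. Measuring a path by its number of missing edges is an idea that also appears in the work of Kogan and Parter~\cite{KP22}.

For unit lengths we round small stars rather than single edges, so that a path advances two hops at a time. This is an LP counterpart of the star covers of Berman, Raskhodnikova and Ruan~\cite{BRR10}. Our gap instance generalizes the random Min-Rep instance used in~\cite{CHK09,DK11} to constraints on $h$ variables. The new difficulty is to make labels in the \emph{middle} of a path expensive. For this we use Behrend's spheres~\cite{Beh46}, as in constructions of unique paths~\cite{Hes03} and of induced matchings~\cite{FLNRRS02}.

\subsection{Concluding Remarks and Future Work}

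We do not determine the true approximability threshold. In particular, an $\tO(n^{1/3})$-approximation for all $k$ remains possible, although by Theorem~\ref{thm:gap} it cannot be proved by comparison with the flow LP. We have not optimized the constant $1/625$. We do not treat edge costs or fault tolerance.

\section{Flow-Based LP Relaxation}\label{sec:LP}

A \emph{demand} is a triple $D=(s,t,L)$. Let $\mathcal P_D$ be the set of simple $s$--$t$ paths of length at most $L$. An edge set \emph{settles} $D$ if it contains such a path. The spanner problem has one demand $(s,t,k\,d_G(s,t))$ for each edge $(s,t)$. The relaxation of~\cite{DK11} is
\begin{equation}\label{LP}
\boxed{
\begin{array}{lll}
\min & \sum_{e\in E}x_e\\[2pt]
\text{s.t.} & \sum_{P\in\mathcal P_D:\,e\in P}f_P\le x_e & \forall D,\ \forall e\in E\\[2pt]
 & \sum_{P\in\mathcal P_D}f_P\ge1 & \forall D\\[2pt]
 & x,f\ge0
\end{array}}
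\end{equation}
Its value $\LP$ is at least $n/2$, since the edges at each vertex have total capacity at least $1$. The \emph{integrality gap} is the largest ratio $\OPT/\LP$ over instances with at most $n$ vertices.

Throughout, $n$ is sufficiently large. ``With high probability'' means with probability $1-n^{-C}$, for a constant $C$ as large as we wish. For vectors $w,x$ indexed by edges we write $x(A)=\sum_{e\in A}x_e$ and $w\cdot x=\sum_ew_ex_e$. The \emph{local set} of a demand is
\[
W_D=\{v: d_G(s,v)+d_G(v,t)\le L\}.
\]

\begin{lemma}[\cite{BGJRW09,DK11}]\label{lem:roots}
For $1\le N\le n$, we can choose $O((n^2/N)\log n)$ edges that with high probability settle every demand with $|W_D|>N$.
\end{lemma}
\begin{proof}
Take shortest-path in- and out-arborescences from $O((n/N)\log n)$ random roots. With high probability each such $W_D$ contains a root, and the two arborescences of that root settle $D$.
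\end{proof}

\section{Approximation for Directed $k$-Spanner}\label{sec:main}

In this section the demands are arbitrary, with at most one per ordered pair of vertices, and $E$ settles all of them. Fix a smallest set $H$ that settles all demands, and fix a path $P_D\in\mathcal P_D$ inside $H$ for each $D$. Suppose for now that we know a number $B\ge\max\{|H|,n\}$.

We may assume that all lengths and bounds are nonnegative integers of value $2^{O(n^6)}$. Indeed, given $y\in\mathbb Q^p$ and an integer $T$, the algorithm of Frank and Tardos~\cite{FT87} finds in polynomial time a vector $\bar y\in\mathbb Z^p$ with $\|\bar y\|_\infty\le2^{4p^3}T^{p(p+2)}$, such that $y\cdot z$ and $\bar y\cdot z$ have the same sign for every integer vector $z$ with $\|z\|_1<T$. Applying it with $T=n+1$ to the vector of lengths and bounds leaves every $\mathcal P_D$ unchanged.

Our parameters are
\[
\alpha=n^{1/2-1/625},\qquad N=n/\alpha,\qquad K=\lceil (N/\alpha)\log^6n\rceil,\qquad \rho=\alpha/\log^2n.
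\]
Thus $K=\tO(n^{2/625})$, and both $N/K$ and $K^2$ are at most $\rho$.

We design a procedure whose input is any vector $x\ge0$ with $x(E)=B$. With high probability it returns either a solution with $\tO(\alpha B)$ edges or a \emph{cut}, meaning a vector $w\in[0,1]^E$ with
\begin{equation}\label{eq:cut}
w\cdot x\le1/4\qquad\text{and}\qquad w(H)\ge1/2.
\end{equation}
Whenever a random edge set turns out to have more than twice its expected size, we redraw it. This at most doubles the probability of any bad event, so it suffices to bound expected sizes.

\subsection{Sampling}\label{sec:sampling}

We first use Lemma~\ref{lem:roots} to settle and discard the demands with $|W_D|>N$, buying $\tO(\alpha B)$ edges. If $B>nK$, the same budget lets us discard all demands with $|W_D|>N/K$.

Next we draw two independent edge sets. The set $R$ contains each edge $e$ independently with probability $\min\{1,\alpha x_e\}$, and $R^+$ does so with probability $\min\{1,(N\log^2n)x_e\}$. We buy $R$ and discard the demands that it settles. An edge outside $R$ is called \emph{missing}. Let $d^{(j)}(u,v)$ be the least length of a $u$--$v$ walk with at most $j$ missing edges. It can be computed by a shortest-path computation in $j+1$ copies of $G$.

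Fix $D=(s,t,L)$; we suppress it in the notation. Let $a(u)$ be the least length of an $s$--$u$ walk in $R$ whose last edge may instead be in $R^+$. Let $b(v)$ be the least length of a $v$--$t$ walk in $R$ whose first edge may instead be in $R^+$. To \emph{boost} a vertex is to buy all edges of $R^+$ incident to it. If $u$ and $v$ are boosted and we have bought a $u$--$v$ walk of length at most $L-a(u)-b(v)$, then $D$ is settled. Boosting each vertex with probability $\tO(1/K)$ costs $\tO(NB/K)=\tO(\alpha B)$ edges.

For a vertex $v$, let
\[
\partial(v)=\{(u,v)\in E: d_R(s,u)+\ell(u,v)<d_R(s,v)\}\ \cup\ \{(v,u)\in E:\ell(v,u)+d_R(u,t)<d_R(v,t)\}.
\]
Define $\partial^+(v)$ in the same way, with $a(v)$ in place of $d_R(s,v)$ and $b(v)$ in place of $d_R(v,t)$.

\begin{lemma}\label{lem:boundary}
With high probability, $x(\partial(v))=O(\log n/\alpha)$ and $x(\partial^+(v))=O(1/(N\log n))$ for all demands and all $v$.
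\end{lemma}
\begin{proof}
By symmetry it suffices to consider edges entering $v\ne s$. Expose all of $R$ except these edges, and let $\pi$ be the distance from $s$ in the exposed graph. Order the edges $(u,v)$ by $\pi(u)+\ell(u,v)$. If $(u,v)\in\partial(v)$, then a shortest $s$--$u$ path in $R$ avoids $v$, so $d_R(s,u)=\pi(u)$. Hence $(u,v)$ precedes every edge of $R$ in the order. The edges before the first sampled one have $x$-value more than $\theta$ with probability at most $e^{-\alpha\theta}$. This proves the first bound. For the second, expose all of $R$, order the edges by $d_R(s,u)+\ell(u,v)$, and argue in the same way with $R^+$.
\end{proof}

Call $v\in W_D$ \emph{$j$-rich} if at least $Kj$ vertices $u$ satisfy
\begin{equation}\label{eq:link}
a(u)+d^{(2j)}(u,v)+b(v)\le L.
\end{equation}

\begin{lemma}\label{lem:rich}
For each $j\ge1$, we can buy $\tO(\alpha B)$ edges that with high probability settle every demand having more than $\rho$ vertices that are $j$-rich.
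\end{lemma}
\begin{proof}
Sample vertex sets $Z_1$ and $Z_2$ independently, taking each vertex with probability $\log^2n/(Kj)$ and $\log^2n/\rho$ respectively. Boost both sets. For every $(u,v)\in Z_1\times Z_2$ with $d^{(2j)}(u,v)<\infty$, buy the missing edges of a walk attaining this value. These walks cost $\tO(n^2/(K\rho))=\tO(\alpha n)$ edges. For a demand as in the statement, with high probability $Z_2$ contains a $j$-rich vertex $v$, and $Z_1$ contains a vertex $u$ satisfying~\eqref{eq:link} with this $v$.
\end{proof}

We apply the lemma for $j=K$ and $j=K^3$ and discard the demands it covers. The demands not yet discarded are called \emph{remaining}.

\subsection{Paths with Few Missing Edges}

The next lemma says that if all short paths have many missing edges, then they can all be cut cheaply with respect to $x$. The functions $f$ and $g$ in it may depend on $R$.

\begin{lemma}\label{lem:few}
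With high probability the following holds for every demand $D$ with $|W_D|\le N$, and all $f,g:W_D\to\mathbb Z\cup\{\infty\}$ whose finite values are $2^{O(n^6)}$ in absolute value. Call a path $Q$ in $G[W_D]$ from $u$ to $v$ \emph{fast} if $f(u)+\ell(Q)+g(v)\le0$. If every fast path has more than $K$ missing edges, then we can compute in polynomial time a vector $w\ge0$ such that $w\cdot x=O(1/\log n)$ and $w(Q)\ge1$ for every fast $Q$.
\end{lemma}
\begin{proof}
All walks in this proof lie in $G[W_D]$. Replace $\infty$ by an integer of value $2^{O(n^6)}$ that is large enough to create no new fast path. Let $M=2^\mu$ be the least power of two that is at least $n^7$. Set
\[
q=\lceil K/\log^2n\rceil,\qquad J=3q(\mu+1),\qquad \nu=\lceil\log_2(qn)\rceil,
\]
so that $2J<K$. Define the integers
\[
\pi_j(v)=\min_u\{f(u)+d^{(j)}(u,v)\},\qquad \sigma_j(v)=\min_u\{d^{(j)}(v,u)+g(u)\}.
\]
They are nonincreasing in $j$. By hypothesis, for all $i,j\le J$, every vertex $v$ and every edge $(u,v)$,
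\begin{equation}\label{eq:infeasible}
\pi_i(v)+\sigma_j(v)\ge1\qquad\text{and}\qquad\pi_i(u)+\ell(u,v)+\sigma_j(v)\ge1.
\end{equation}

\paragraph{Construction of $w$.}
Let $0\le r\le\mu$, and let $c\in[-1,M]$ be a multiple of $2^r$. Put $j=3q(\mu-r)$ and $\lambda=2^c/q$, and define
\[
\phi_c(v)=\min_{0\le i\le3q}\{\pi_{j+i}(v)+i\lambda\},\qquad \gamma(v)=\pi_j(v)+\sigma_j(v).
\]
Then $\pi_J\le\pi_{j+3q}\le\phi_c\le\pi_j$. Call $v$ \emph{sharp} if $\gamma(v)\le2^{c-\nu}$, and \emph{relevant} if $2^{c-\nu}<\gamma(v)\le2^{c+2^r+1}$. Note that $2^{c-\nu}\le\lambda/n$. Let $A_{r,c}$ consist of the edges $(u,v)$ such that $v$ is relevant and either
\begin{itemize}
\item $u$ is relevant and $\phi_c(v)>\phi_c(u)+\ell(u,v)$, or
\item $u$ is sharp and $\phi_c(v)>\pi_j(u)+\ell(u,v)$.
\end{itemize}
Every edge $(u,v)\in R$ satisfies $\phi_c(v)\le\phi_c(u)+\ell(u,v)$, so $A_{r,c}$ is disjoint from $R$. Let $A_r=\bigcup_cA_{r,c}$. Define $A'_r$ in the same way after reversing all edges and exchanging $f$ and $g$. Let $A=\bigcup_r(A_r\cup A'_r)$, and let $w$ equal $1/q$ on $A$ and $0$ elsewhere.

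\paragraph{The cost of $w$.}
Fix $r$. We count the edge sets that can occur as $A_r$, over all choices of $R,f,g$. The integers $\lceil\log_2\gamma(v)\rceil$ can be chosen in at most $(M+1)^N$ ways, and they determine which vertices are sharp and which are relevant for each $c$. Each vertex is relevant for at most $\nu+2=O(\log n)$ values of $c$. So $A_r$ is now determined by the truth values of $O(N^2\log n)$ fixed linear inequalities in $O(N\log n)$ real unknowns. The unknowns are the numbers $\pi_j(v)$, and the numbers $\phi_c(v)$ for $v$ relevant.

A system of $T$ linear inequalities in $p$ unknowns has at most $(T+1)^p$ truth patterns, by the Sauer--Shelah lemma. Hence $A_r$ belongs to a family of $\exp(O(N\log^2n))$ sets that does not depend on $R,f,g$. A fixed set $S$ is disjoint from $R$ with probability at most $e^{-\alpha x(S)}$. By a union bound, with high probability every member of the family that is disjoint from $R$ has $x$-value $O(N\log^2n/\alpha)$. The same holds for $A'_r$. Therefore $x(A)=O(N\log^3n/\alpha)$ and $w\cdot x=O(1/\log n)$.

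\paragraph{Fast paths are cut.}
Suppose that a fast path $Q$, starting at $u_0$, has fewer than $q$ edges in $A$. For $v\in Q$ let $\tau(v)=f(u_0)+\ell(Q[u_0,v])$, and put
\[
\Delta_i=\max_{v\in Q}\ \max\{\pi_i(v)-\tau(v),\ \sigma_i(v)+\tau(v)\}.
\]
We have $\Delta_0\le2^M$, and $\Delta_J\ge1$ by~\eqref{eq:infeasible} and integrality. We claim that, for $r,c,j$ as above,
\begin{equation}\label{eq:step}
\Delta_j\le2^{c+2^r}\ \text{ and }\ \Delta_J\le2^{c+1}\quad\Longrightarrow\quad\Delta_{j+3q}\le2^c.
\end{equation}

Assume the two hypotheses and write $\phi=\phi_c$. Every $v\in Q$ has $\gamma(v)\le2\Delta_j$, so it is sharp or relevant. The quantity $\phi-\tau$ is at most $0$ at $u_0$. We show by induction along $Q$ that it increases by at most $\lambda$ on an edge of $A_{r,c}$, and by at most $\lambda/n$ on any other edge. It therefore never exceeds $q\lambda=2^c$.

Let $(u,v)$ be the next edge of $Q$, so that $\phi(u)\le\tau(u)+2^c$. If the minimum defining $\phi(u)$ were attained at $i=3q$, then
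\[
\pi_{j+3q}(u)=\phi(u)-3\cdot2^c\le\tau(u)-2^{c+1}\le\tau(u)-\Delta_J\le-\sigma_J(u),
\]
contrary to~\eqref{eq:infeasible}. So it is attained at some $i<3q$. Allowing one more missing edge gives $\phi(v)\le\phi(u)+\ell(u,v)+\lambda$.

Now suppose $(u,v)\notin A_{r,c}$. If $v$ is sharp, then by~\eqref{eq:infeasible},
\[
\phi(v)\le\pi_j(v)=\gamma(v)-\sigma_j(v)\le\lambda/n+\pi_J(u)+\ell(u,v)\le\lambda/n+\phi(u)+\ell(u,v).
\]
If $u$ and $v$ are both relevant, then $\phi(v)\le\phi(u)+\ell(u,v)$. If $v$ is relevant and $u$ is sharp, then $\phi(v)\le\pi_j(u)+\ell(u,v)$, and
\[
\pi_j(u)=\gamma(u)-\sigma_j(u)\le\lambda/n+\pi_J(u)\le\lambda/n+\phi(u).
\]
This completes the induction, so $\pi_{j+3q}-\tau\le2^c$ on $Q$. Since $Q$ is fast, $\sigma_j+\tau\le0$ at its last vertex. The same argument in reverse, with $-\tau$ in place of $\tau$, gives $\sigma_{j+3q}+\tau\le2^c$ on $Q$. This proves~\eqref{eq:step}.

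Finally, choose the integer $c^*\ge-1$ with $2^{c^*}<\Delta_J\le2^{c^*+1}$, and let $c_r$ be the least multiple of $2^r$ that is at least $c^*$. Apply~\eqref{eq:step} with $c=c_r$ for $r=\mu,\mu-1,\dots,0$. The second hypothesis always holds. The first holds for $r=\mu$ because $c_\mu\ge0$. After that it follows from the previous step, because $c_{r+1}\le c_r+2^r$. The last step gives $\Delta_J\le2^{c_0}=2^{c^*}$, a contradiction.
\end{proof}

\subsection{Cores}

Let $D$ be a remaining demand and write $P=P_D$. Let $u$ be the first vertex of $P$ with $d_R(s,u)>\ell(P[s,u])$. It exists because $R$ does not settle $D$. Let $v$ be the last vertex of $P[u,t]$ with $d_R(v,t)>\ell(P[v,t])$, or let $v=u$ if there is none. The \emph{core} of $D$ is $Q_D=P[u,v]$. The algorithm does not know the core, but it can compute a short list of places where the core may lie.

\begin{lemma}\label{lem:core}
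With high probability we can compute, for each remaining demand $D$, a list of vertex sets called \emph{options}, each of size at most $K^5$ and of total size at most $NK^4$, with the following property. Given any set $Y$ of at most $2K^2$ vertices, we can compute $w_D\in[0,1]^E$ with $w_D\cdot x\le1/4$ such that, if $w_D(P_D)<1$, then $B\le nK$ and
\begin{enumerate}
\item[(i)] the ends $u,v$ of $Q_D$ lie outside $Y$, and $a(u)+\ell(Q_D)+b(v)\le L$;
\item[(ii)] $Q_D$ has at most $K^3$ vertices, and they all lie in a single option of $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $j\in\{K,K^3\}$ and $z\in W_D$, let $b_j(z)$ be the minimum of $L+1$ and the numbers $d^{(j)}(z,v)+b(v)$, over all $v\in W_D$ that are not $j$-rich. Let
\[
U_j(z)=\{u\in W_D: a(u)+d^{(j)}(u,z)+b_j(z)\le L\}.
\]
If this set is nonempty, then $b_j(z)$ is attained at some $v$ that is not $j$-rich. Every $u\in U_j(z)$ satisfies~\eqref{eq:link} with this one $v$. Hence $|U_j(z)|<Kj$.

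For $u\in W_D$ put $C_u=\{z\in W_D:u\in U_{K^3}(z)\}$. Then $\sum_u|C_u|\le NK^4$. The options are the sets $C_u$ of size at most $K^5$. At most $N/K\le\rho$ of the sets $C_u$ are larger than this.

Let $Z$ consist of $\lceil\rho/K^2\rceil$ independent random vertices of $W_D$. If the core has more than $K^3$ vertices, then it avoids $Z$ with probability at most $e^{-K\rho/N}\le e^{-\log^4n}$. We assume that this does not happen. The set $U^*=\bigcup_{z\in Z}U_K(z)$ has size $O(\rho)$.

We apply Lemma~\ref{lem:few} twice. Values not specified below are $\infty$.
\begin{enumerate}
\item Take $f(z)=1-b_K(z)$ for all $z$, and $g(v)=b(v)$ for $v$ not $K$-rich. By the definition of $b_K$, no fast path has at most $K$ missing edges. We obtain a vector $w^1$.
\item Take $f(u)=a(u)-L$ for $u\notin U^*$, and $g(z)=b_K(z)$ for $z\in Z$. By the definition of $U^*$, no fast path has at most $K$ missing edges. We obtain a vector $w^2$.
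\end{enumerate}

Let $F$ consist of $Y$, $U^*$, the $K$-rich and $K^3$-rich vertices, and the vertices $u$ with $|C_u|>K^5$. If $B>nK$, add all of $W_D$ to $F$; recall that $|W_D|\le N/K$ in this case. Since $D$ is remaining, $|F|=O(\rho)$. Let $w_D$ equal $1$ on
\[
\bigcup_{v\in F}\partial(v)\ \cup\bigcup_{v\in W_D}\partial^+(v),
\]
and equal $\min\{1,w^1_e+w^2_e\}$ on every other edge $e$. Lemmas~\ref{lem:boundary} and~\ref{lem:few} give $w_D\cdot x=O(1/\log n)\le1/4$.

Suppose that $w_D(P)<1$, and let $u,v$ be the ends of the core. The edge $(u',u)$ of $P$ satisfies
\[
d_R(s,u')+\ell(u',u)\le\ell(P[s,u])<d_R(s,u),
\]
so it lies in $\partial(u)$. Hence $u\notin F$, which implies $B\le nK$. This edge is not in $\partial^+(u)$, so $a(u)\le\ell(P[s,u])$. In the same way $v\notin F$ and $b(v)\le\ell(P[v,t])$. (If $v=u$ was chosen by default, use $b(u)\le d_R(u,t)\le\ell(P[u,t])$.) This proves~(i).

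Suppose that the core contains some $z\in Z$. The path $P[z,v]$ is not fast in the first application, because $w^1(P)<1$. Thus $b_K(z)\le\ell(P[z,v])+b(v)$. By~(i), $P[u,z]$ is then fast in the second application, contradicting $w^2(P)<1$. So the core avoids $Z$ and has at most $K^3$ vertices. As $v$ is not $K^3$-rich, (i) now shows that $u\in U_{K^3}(z)$ for every vertex $z$ of the core. The core therefore lies in $C_u$, which is an option because $u\notin F$.
\end{proof}

\subsection{Propagation}

For each remaining demand we maintain a \emph{matching} $M_D$. This is a set of vertex-disjoint pairs $(u,v)$, with $u=v$ allowed, such that the edges bought so far contain a $u$--$v$ path of length at most $L-a(u)-b(v)$. At the start and after every purchase, we extend each $M_D$ greedily until it is maximal or has $K^2$ pairs. A demand is \emph{active} while $|M_D|<K^2$.

An option \emph{contains} an edge if it contains both of its ends. Options are counted with multiplicity. For an unbought edge $e$ and powers of two $\kappa_1,\kappa_2,\kappa_3\in[1,n^2]$, define $S_0=\{e\}$ and
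\[
S_{i}=\left\{e'\text{ unbought}:\ \begin{array}{l}\text{at least $\kappa_i$ options of active demands}\\ \text{contain both $e'$ and an edge of $S_{i-1}$}\end{array}\right\},\qquad i=1,2,3.
\]
The nonempty sets $S_1,S_2,S_3$ that arise in this way are the \emph{candidates}. There are polynomially many of them. Algorithm~\ref{alg:main} is the complete procedure.

\begin{algorithm}[ht]
\caption{Round $x$ or return a cut}\label{alg:main}
Make the purchases of Section~\ref{sec:sampling}, and compute the options and initial matchings\;
\While{some demand is active}{
 $m\leftarrow$ the number of active demands\;
 Buy every edge contained in more than $K^{10}m/B$ options of active demands\;
 \While{more than $m/2$ demands are active}{
  \eIf{buying some candidate $S$ would enlarge at least $|S|K^2m/(\alpha B)$ matchings}
  {buy $S$\;}
  {\Return the average of $w_D$ over active $D$, taking $Y$ to be the vertices of $M_D$\;}
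 }
}
Boost each vertex independently with probability $(\log n)/K$\;
\Return all edges bought\;
\end{algorithm}

\begin{lemma}\label{lem:propagate}
Assume the conclusion of Lemma~\ref{lem:core}. If Algorithm~\ref{alg:main} returns a vector, then that vector is a cut.
\end{lemma}
\begin{proof}
The returned vector $w$ satisfies $w\cdot x\le1/4$. Call an active demand \emph{good} if $w_D(P_D)<1$. If at most half of the active demands are good, then $w(H)\ge1/2$, as required. Otherwise there are at least $m/4$ good demands, and $B\le nK$. We show that in this case some candidate would have been bought.

For a good demand $D$, let $Q_D^-\subseteq H$ be the set of unbought edges of its core. By Lemma~\ref{lem:core}(i), any purchase that includes $Q_D^-$ enlarges $M_D$. Since $M_D$ is maximal, $Q_D^-$ is nonempty.

As long as some edge lies in at least one but fewer than $m/(8B)$ of the sets $Q_D^-$, delete the demands that use it. Fewer than $m/8$ demands are deleted, because $|H|\le B$. Let $\mathcal T\ne\emptyset$ be the set of good demands that are left, and let $H'=\bigcup_{D\in\mathcal T}Q_D^-$.

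Start from any $e\in H'$. We choose the thresholds $\kappa_i$ in turn, and write $n_i=|S_i\cap H'|$, so $n_0=1$. Given $S_i$, let $\mathcal T_i$ consist of the demands $D\in\mathcal T$ for which $Q_D^-$ meets $S_i$. Cores have at most $K^3$ edges, so
\begin{equation}\label{eq:Ti}
|\mathcal T_i|\ge\frac{n_im}{8BK^3}.
\end{equation}
Define the \emph{load} of an edge to be the number of $D\in\mathcal T_i$ with that edge in $Q_D^-$. Put $\Lambda=2\log_2n+1$. There is a power of two $\kappa_{i+1}$ such that, for at least $|\mathcal T_i|/\Lambda$ demands $D\in\mathcal T_i$, the smallest load in $Q_D^-$ lies in $[\kappa_{i+1},2\kappa_{i+1})$.

By Lemma~\ref{lem:core}(ii), every edge of load at least $\kappa_{i+1}$ belongs to $S_{i+1}$. So buying $S_{i+1}$ enlarges at least $|\mathcal T_i|/\Lambda$ matchings. Counting the edges with load in $[\kappa_{i+1},2\kappa_{i+1})$ also gives
\[
n_{i+1}\ge\frac{|\mathcal T_i|}{2\Lambda\kappa_{i+1}}.
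\]
On the other hand, each unbought edge is contained in at most $K^{10}m/B$ options of active demands, and each option contains at most $K^{10}$ edges. Hence
\[
|S_{i+1}|\le\frac{|S_i|K^{20}m}{B\kappa_{i+1}}.
\]
Together with~\eqref{eq:Ti}, these bounds give $|S_{i+1}|/n_{i+1}\le\Theta|S_i|/n_i$, where $\Theta=16\Lambda K^{23}$. Thus $|S_i|\le\Theta^in_i$, and
\[
\frac{|S_1|}{n_0}\cdot\frac{|S_2|}{n_1}\cdot\frac{|S_3|}{n_2}\le\Theta^6n_3\le\Theta^6B.
\]
So $|S_{i+1}|\le\Theta^2B^{1/3}n_i$ for some $i\le2$. By~\eqref{eq:Ti}, this candidate enlarges at least $|S_{i+1}|\,m/(\eta B)$ matchings, where
\[
\eta=8\Lambda K^3\Theta^2B^{1/3}=\tO\big(K^{49}(nK)^{1/3}\big).
\]
Finally, $K^2\eta=\tO(n^{1/3+308/1875})=\tO(n^{933/1875})$, whereas $\alpha=n^{934.5/1875}$. Hence $\eta\le\alpha/K^2$, and the candidate passes the test.
\end{proof}

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, for any set of demands, with high probability settles all of them using $\tO(n^{1/2-1/625}(\OPT+n))$ edges, where $\OPT$ is the size of a smallest solution. In particular, the directed $k$-spanner problem has an $O(n^{0.499})$-approximation for every $k\ge1$ and arbitrary edge-lengths.
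\end{theorem}
\begin{proof}
We first check that Algorithm~\ref{alg:main} does what was promised. Its outer loop runs $O(\log n)$ times. The options of one demand contain at most $K^5\cdot NK^4$ edges, counted with multiplicity. So the first purchase in an iteration has at most $NB/K\le\alpha B$ edges. During the iteration, matchings are enlarged at most $K^2m$ times, so the candidates bought have at most $\alpha B$ edges in total. Every candidate bought enlarges a matching, so the running time is polynomial.

If the loop ends, each remaining demand has $K^2$ disjoint pairs. With probability at least $1-e^{-\log^2n}$, both ends of one of these pairs are boosted, which settles the demand. So with high probability we obtain either a solution with $\tO(\alpha B)$ edges or, by Lemma~\ref{lem:propagate}, a cut.

Start with $x_e=B/|E|$ for all $e$. Whenever a cut $w$ is returned, multiply each $x_e$ by $1+w_e$, rescale so that $x(E)=B$, and run Algorithm~\ref{alg:main} again with fresh randomness. By~\eqref{eq:cut}, each update increases $\sum_{e\in H}\ln x_e$ by at least
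\[
w(H)\ln2-|H|\ln\Big(1+\frac1{4B}\Big)\ge\frac{\ln2}2-\frac14>0.09.
\]
Since $x_e\le B$ always holds, the total increase is at most $B\ln|E|$. A solution is therefore returned within $O(B\log n)$ rounds.

We run this many rounds for each $B=n,2n,4n,\dots$ up to $2n^2$, and output the smallest feasible set found. One of these values lies between $\max\{\OPT,n\}$ and twice that number. For spanners, $\OPT\ge n-1$.
\end{proof}

\section{Directed Unit-Length $k$-Spanner}\label{sec:unit}

Fix $k\ge3$ and assume unit lengths. LP~\eqref{LP} now has polynomial size; let $(x,f)$ be an optimal solution. In this section we set
\[
h=\lceil k/2\rceil,\qquad \alpha=n^{(h-1)/(2h-1)},\qquad N=n/\alpha,
\]
so that $\alpha^h=N^{h-1}$. We use Lemma~\ref{lem:roots} for the demands with $|W_D|>N$. For the others, we run $h$ batches of $\lceil C\alpha\log n\rceil$ independent \emph{trials} of Algorithm~\ref{alg:trial}, where $C$ is a large constant depending on $k$.

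\begin{algorithm}[ht]
\caption{One trial}\label{alg:trial}
\For{every vertex $v$ and every integer $0\le j\le3\log_2n$, independently}{
 With probability $2^{-j}$, activate $(v,j)$\;
 If it is activated, buy each edge $e$ incident to $v$ independently with probability $\min\{1,2^jx_e\}$\;
}
\end{algorithm}

\begin{lemma}\label{lem:unit}
With high probability the $h$ batches settle every demand with $|W_D|\le N$.
\end{lemma}
\begin{proof}
Scale the flow of $D=(s,t,k)$ to value $1$. Pad each flow path to a sequence $v_0=s,v_1,\dots,v_{2h}=t$ by repeating $t$. We regard the loop at $t$ as a free edge of capacity $1$ and length $0$. As long as the flow with $v_{2i}=w$ is positive but less than $1/(2hN)$, for some $1\le i\le h$ and some $w$, delete that flow. At least $1/2$ of the flow survives. Let $y_i(w)$ be the surviving flow with $v_{2i}=w$.

Let $X_i$ be the set of vertices $w$ with $y_i(w)>0$ that are within distance $\min\{2i,k\}$ of $s$, using edges from the first $i$ batches. We show by induction that with high probability
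\[
y_i(X_i)\ge\mu_i:=\tfrac12(\alpha/N)^i.
\]
This holds for $i=0$, and for $i=h$ it implies $t\in X_h$. Note that $\alpha\mu_i\ge1/2$ for $i<h$.

Consider a trial of batch $i+1$. Let $X$ be the part of $X_{i+1}$ reached so far, and suppose that $y_{i+1}(X)<\mu_i/2$. The paths with $v_{2i}\in X_i$ and $v_{2i+2}\notin X$ then carry flow at least $\mu_i/2$. Let $g(v)$ be the part of this flow with $v_{2i+1}=v$. The vertices with $g(v)\ge\mu_i/(4n)$ account for at least $\mu_i/4$ of it.

For each such $v$, choose $j$ with $g(v)/2<2^{-j}\le g(v)$. This $j$ is in the allowed range. The edges that this flow uses to enter $v$ have total capacity at least $g(v)$, and so do the edges that it uses to leave $v$. With probability at least $\frac12g(v)(1-1/e)^2$, the pair $(v,j)$ is activated and buys an edge of each kind. This adds a new vertex to $X$. (If $k$ is odd and $i+1=h$, the second edge is the loop, so the distance is at most $k$.)

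These events are independent for different $v$. So the trial succeeds with probability $\Omega(\mu_i)$, and a success increases $y_{i+1}(X)$ by at least $1/(2hN)$. By a Chernoff bound, with high probability the batch either reaches $y_{i+1}(X)\ge\mu_i/2$ or has $\Omega(C\alpha\mu_i\log n)$ successes. In both cases $y_{i+1}(X_{i+1})\ge\mu_{i+1}$.
\end{proof}

\begin{theorem}\label{thm:unit}
For fixed $k\ge3$ and unit lengths, there is a polynomial-time algorithm that with high probability returns a $k$-spanner, and whose output has expected size $O(n^{(h-1)/(2h-1)}\log^2n)\cdot\LP$.
\end{theorem}
\begin{proof}
Correctness follows from Lemmas~\ref{lem:roots} and~\ref{lem:unit}. The arborescences have $O(\alpha n\log n)$ edges, and $\LP\ge n/2$. Each of the $O(\alpha\log n)$ trials buys a given edge $e$ with probability $O(x_e\log n)$.
\end{proof}

\section{Integrality Gap}\label{sec:gap}

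Fix $h\ge2$. Let $p$ be a large multiple of $h$, and set
\[
m=2^p,\qquad m'=m^{1-1/h},\qquad q=m^p,\qquad r=(m')^p=q^{1-1/h}.
\]
By the pigeonhole principle there are a set of \emph{colors} $\Gamma\subseteq[m]^p$ and a set of \emph{slopes} $\Sigma\subseteq[m']^p$, each lying on a sphere about the origin, with $|\Gamma|\ge q/(pm^2)$ and $|\Sigma|\ge r/(pm^2)$. For two vectors $\beta,\beta'$ on such a sphere,
\begin{equation}\label{eq:sphere}
\langle\beta,\beta'\rangle\le\|\beta\|^2,\qquad\text{with equality only if }\beta'=\beta.
\end{equation}
For each color $\beta$, choose $z_\beta$ so that $Y_\beta=\{y\in[m]^p:\langle\beta,y\rangle=z_\beta\}$ has at least $q/(pm^2)$ elements.

A \emph{line} is a pair $\lambda=(a,\sigma)\in[m']^p\times\Sigma$. Its points are $a_i=a+(i-1)\sigma$ for $i\in[h]$, and they lie in $I=[hm']^p$. Let $\mathcal L$ be the set of lines, so $|\mathcal L|=r|\Sigma|$. For each line $\lambda$ and each $i\in[h-1]$, choose an independent uniform \emph{shift} $\xi_{\lambda,i}\in[m]^p$.

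The graph has layers $V_0,\dots,V_{2h-1}$. The first is $V_0=I\times\Gamma$, the last is $V_{2h-1}=I\times\Gamma\times[2hpm^2]$, and each of the others is a copy of $I\times[2hm]^p$. We include the following edges whenever both ends exist.
\begin{itemize}
\item \emph{Colored edges} go from $V_{2i-2}$ to $V_{2i-1}$, for $i\in[h]$. The edge of color $\beta$ at \emph{site} $(i,a)$ with \emph{label} $y$ is
\[
\begin{array}{ll}
(a,\beta)\to(a,y) & \text{if } i=1,\text{ where we require } y\in Y_\beta,\\
(a,y)\to(a,y+\beta) & \text{if } 1<i<h,\\
(a,y)\to(a,\beta,\langle\beta,y\rangle) & \text{if } i=h.
\end{array}
\]
\item \emph{Connectors} go from $V_{2i-1}$ to $V_{2i}$, for $i\in[h-1]$. They are the edges $(a_i,y)\to(a_{i+1},y+\xi_{\lambda,i})$, over all lines $\lambda$ and all $y$.
\item For each line $\lambda$ and color $\beta$, a \emph{long edge} $e_{\lambda,\beta}$ goes from $(a_1,\beta)\in V_0$ to $(a_h,\beta,z)\in V_{2h-1}$, where
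\[
z=z_\beta+(h-2)\|\beta\|^2+\sum_{i=1}^{h-1}\langle\beta,\xi_{\lambda,i}\rangle.
\]
\end{itemize}
Colored edges and connectors have length $1$. We complete the instance in one of two ways.
\begin{itemize}
\item \emph{Unit lengths, integer $k\ge2h-1$.} For each $i<2h-1$, add a new path on $k-1$ vertices. Join all of $V_i$ to its first vertex, and join its last vertex to all of $V_{i+1}$. Every edge has length $1$.
\item \emph{Arbitrary lengths, $k>1$.} For each $i<2h-1$, add one new vertex, with edges of length $k/2$ from all of $V_i$ and to all of $V_{i+1}$. Long edges have length $(2h-1)/k$.
\end{itemize}
We call the added parts \emph{hubs}. In both versions, crossing a hub takes length exactly $k$. For fixed $h$ and $k$, the number of vertices is $n=rq\cdot2^{O(p)}$.

\begin{lemma}\label{lem:paths}
Apart from $e_{\lambda,\beta}$ itself, there are exactly $|Y_\beta|$ paths of stretch at most $k$ between its ends, and they are edge-disjoint. Each uses edges of color $\beta$ at the sites $(i,a_i)$ of $\lambda$, with labels satisfying
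\begin{equation}\label{eq:labels}
y_1\in Y_\beta,\qquad y_2=y_1+\xi_{\lambda,1},\qquad y_{i+1}=y_i+\beta+\xi_{\lambda,i}\quad(1<i<h).
\end{equation}
\end{lemma}
\begin{proof}
Every other path between these vertices visits all the layers. If it uses a hub, its length is at least $k+2h-2$, which is too long in both versions. Otherwise its length is $2h-1$, which is allowed.

In the latter case, the slopes of its connectors sum to $(h-1)\sigma$, where $\sigma$ is the slope of $\lambda$. By~\eqref{eq:sphere} they all equal $\sigma$, so the connectors belong to $\lambda$. Let $\beta_2,\dots,\beta_{h-1}$ be the colors of its inner colored edges. The value of $z$ forces $\sum_i\langle\beta,\beta_i\rangle=(h-2)\|\beta\|^2$, so they all equal $\beta$. Conversely, each $y_1\in Y_\beta$ gives a path through~\eqref{eq:labels}, since all coordinates stay below $2hm$. Different choices of $y_1$ give different labels in every layer.
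\end{proof}

\begin{lemma}\label{lem:sound}
For some choice of the shifts, $\OPT\ge qr^2\,2^{-O(p)}$.
\end{lemma}
\begin{proof}
Let $T=|\mathcal L|/(C\log q)$ for a large constant $C$. The colored edges do not depend on the shifts. Fix a color $\beta$ and a set $F$ of at most $T$ edges of that color. Say that $F$ \emph{serves} $\lambda$ if it contains the $h$ colored edges of one of the paths in Lemma~\ref{lem:paths}.

Call a site \emph{heavy} if $F$ has more than $r/16$ edges there. There are at most $16T/r$ heavy sites, and each lies on at most $|\Sigma|\le r$ lines. So at most $16T\le|\mathcal L|/4$ lines have a heavy site.

By~\eqref{eq:labels}, a choice of $h$ labels determines all $h-1$ shifts of a line. A line with no heavy site is therefore served with probability at most $(r/16)^h/q^{h-1}\le2^{-8}$, independently of the other lines. The probability that at least $|\mathcal L|/4$ such lines are served is at most $2^{|\mathcal L|}\cdot2^{-2|\mathcal L|}$.

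There are $q^{O(T)}\le2^{|\mathcal L|/2}$ choices of $(\beta,F)$. Hence we can fix the shifts so that every such $F$ serves at most half of the lines. For each color $\beta$, a spanner must then contain either more than $T$ edges of color $\beta$, or at least $|\mathcal L|/2\ge T$ long edges $e_{\lambda,\beta}$. So $\OPT\ge|\Gamma|\,T=qr^2\,2^{-O(p)}$.
\end{proof}

\begin{theorem}\label{thm:gap}
For unit lengths and fixed $k\ge3$, the integrality gap of LP~\eqref{LP} is $n^{(h-1)/(2h-1)\pm o(1)}$, where $h=\lceil k/2\rceil$. For arbitrary lengths and fixed $k>1$, it is $n^{1/2\pm o(1)}$.
\end{theorem}
\begin{proof}
In the instance above, give capacity $1$ to the $O(n)$ hub edges, capacity $pm^2/q$ to colored edges and connectors, and capacity $0$ to long edges. A hub edge carries its own demand. A colored edge or connector is routed through a hub. A long edge splits its flow equally among the paths of Lemma~\ref{lem:paths}. So this solution is feasible.

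There are at most $rq^2\,2^{O(p)}$ colored edges and connectors, so $\LP\le rq\,2^{O(p)}$. By Lemma~\ref{lem:sound},
\[
\frac{\OPT}{\LP}\ge r\,2^{-O(p)}=n^{(h-1)/(2h-1)}\,2^{-O(\sqrt{\log n})}.
\]
Consecutive admissible values of $p$ change $n$ by a factor of $2^{O(p)}$, so this bound holds for all large $n$.

For unit lengths take $h=\lceil k/2\rceil$. The matching upper bound is Theorem~\ref{thm:unit}. For arbitrary lengths, $h$ may be any constant, which gives $n^{1/2-\epsilon}$ for every $\epsilon>0$. The matching upper bound is the $O(\sqrt n\log n)$ rounding of~\cite{BBMRY13}, whose relaxation is no stronger than LP~\eqref{LP}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Beh46} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA} 32 (1946).

\bibitem{BBMRY13} P.~Berman, A.~Bhattacharyya, K.~Makarychev, S.~Raskhodnikova and G.~Yaroslavtsev. Approximation algorithms for spanner problems and Directed Steiner Forest. \emph{Inf. Comput.} 222 (2013).

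\bibitem{BRR10} P.~Berman, S.~Raskhodnikova and G.~Ruan. Finding sparser directed spanners. FSTTCS 2010.

\bibitem{BCCFV10} A.~Bhaskara, M.~Charikar, E.~Chlamt\'a\v{c}, U.~Feige and A.~Vijayaraghavan. Detecting high log-densities: an $O(n^{1/4})$ approximation for densest $k$-subgraph. STOC 2010.

\bibitem{BGJRW09} A.~Bhattacharyya, E.~Grigorescu, K.~Jung, S.~Raskhodnikova and D.~P. Woodruff. Transitive-closure spanners. SODA 2009.

\bibitem{BM10} A.~Bhattacharyya and K.~Makarychev. Improved approximation for the directed spanner problem. arXiv:1012.4062.

\bibitem{CJMN25} P.~Chalermsook, Y.~Jiang, S.~Mukhopadhyay and D.~Nanongkai. Shortcuts and transitive-closure spanners approximation. arXiv:2502.08032.

\bibitem{CHK09} M.~Charikar, M.~Hajiaghayi and H.~Karloff. Improved approximation algorithms for label cover problems. ESA 2009.

\bibitem{Cla95} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM} 42 (1995).

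\bibitem{DK11} M.~Dinitz and R.~Krauthgamer. Directed spanners via flow-based linear programs. STOC 2011. arXiv:1011.3701.

\bibitem{DNZ20} M.~Dinitz, Y.~Nazari and Z.~Zhang. Lasserre integrality gaps for graph spanners and related problems. WAOA 2020. arXiv:1905.07468.

\bibitem{DZ16} M.~Dinitz and Z.~Zhang. Approximating low-stretch spanners. SODA 2016.

\bibitem{EP07} M.~Elkin and D.~Peleg. The hardness of approximating spanner problems. \emph{Theory Comput. Syst.} 41 (2007).

\bibitem{FLNRRS02} E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld and A.~Samorodnitsky. Monotonicity testing over general poset domains. STOC 2002.

\bibitem{FT87} A.~Frank and \'E.~Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. \emph{Combinatorica} 7 (1987).

\bibitem{Hes03} W.~Hesse. Directed graphs requiring large numbers of shortcuts. SODA 2003.

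\bibitem{KP22} S.~Kogan and M.~Parter. Having hope in hops: new spanners, preservers and lower bounds for hopsets. FOCS 2022.

\bibitem{PS89} D.~Peleg and A.~A. Sch\"affer. Graph spanners. \emph{J. Graph Theory} 13 (1989).

\end{thebibliography}

\end{document}
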